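\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\er}{\mathfrak e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Instability of Periodic Waves]{NONLINEAR INSTABILITY OF PERIODIC TRAVELING WAVES OF NONINTEGRABLE KDV EQUATIONS UNDER LOCALIZED PERTURBATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Periodic waves of the Korteweg--de Vries equation are known to be stable, up to a phase modulation, under localized perturbations. We prove that this fails for \emph{every} nonconstant periodic traveling wave of $u_t+(f(u))_x+u_{xxx}=0$ when $f$ is a polynomial of degree at least four. No assumption is made on the amplitude or on the spectrum. Perturbations that are arbitrarily small in any prescribed Sobolev space become arbitrarily large in $H^s(\R)$, for any $s>1$, even after the phase is adjusted separately on each period. Perturbations that are arbitrarily small in $H^\sigma(\R)$, $\sigma<1$, become arbitrarily large in $L^2(\R)$. The same holds for smooth $f$ under one explicit condition. The mechanism is a long chain of three-wave resonances whose coupling vanishes in the integrable cases. We also show that a generic perturbation is unbounded, and that subharmonic stability cannot be uniform in the period.
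\end{abstract}

\maketitle

\section{Introduction}

The stability of a periodic traveling wave depends on the class of perturbations. When these have the period of the wave, the problem reduces to the positivity of a linear operator under finitely many constraints. This is how the waves of the Korteweg--de Vries (KdV) equation and of its generalizations were treated in \cite{ABS,J}, and Alves, Natali and Pastor \cite{ANP} gave criteria for a general dispersion. As noted in \cite{ANP}, those criteria do not reach localized perturbations, or perturbations with a multiple period. The localized problem goes back to Benjamin \cite{Be}. For KdV it was solved recently by Bukieda and de Rijk \cite{BdR}, who used a higher conservation law to prove stability up to a modulation of the phase. For spectrally stable waves of nonintegrable KdV equations it has remained open; see \cite{BMR}.

In this paper we show that the answer in the nonintegrable case is negative. We consider
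\begin{equation}\label{gkdv}
u_t+(f(u))_x+u_{xxx}=0,\qquad x\in\R,
\end{equation}
where $f:\R\to\R$ is smooth. Let $\phi(x-ct)$ be a nonconstant periodic traveling wave, so that for some constant $A$
\begin{equation}\label{ode}
\F(\phi)=0,\qquad \F(u):=-u_{xx}+cu-f(u)+A .
\end{equation}
After a translation and a scaling, which multiplies $f$ by a constant, $\phi$ has minimal period $2\pi$, is even, and is strictly decreasing on $(0,\pi)$. We always work in the frame of the wave, where \eqref{gkdv} reads
\begin{equation}\label{eq}
u_t=\partial_x\F(u).
\end{equation}
The linearized operator and the coefficient of the quadratic term are
\[
\A=\partial_x\LL,\qquad \LL=-\partial_x^2+q,\qquad q=c-f'(\phi),\qquad g=f''(\phi).
\]

A localized perturbation may shift different parts of a wave train by different amounts, and this should not count as an instability. We therefore measure the distance to the wave by
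\begin{equation}\label{dist}
d_s(u)^2=\sum_{n\in\Z}\ \inf_{r\in\R}\|u-\phi(\cdot+r)\|_{H^s(I_n)}^2,\qquad I_n=(2\pi n,2\pi n+4\pi),\quad s\ge0 .
\end{equation}
The shift is chosen anew on each cell, so phase modulations are allowed. For instance, $\|u-\phi(\cdot+\theta)\|_{H^2}+\|\theta_x\|_{H^1}\le\delta\le1$ implies $d_2(u)\le C\delta$. Thus the theorem of \cite{BdR} gives, for KdV and small smooth perturbations,
\begin{equation}\label{kdvstab}
\sup_{t\ge0}d_2(u(t))\le C\|u(0)-\phi\|_{H^2(\R)} .
\end{equation}

We make a single assumption.
\begin{enumerate}
\item[$(H)$] The functions $(\LL\partial_x)^jg$, $j=0,1,2,\dots$, span a space of infinite dimension.
\end{enumerate}
If $f$ is a polynomial of degree at most three, then $\LL\partial_xg=0$ and $(H)$ fails. These are the integrable cases. If $f$ is a polynomial of degree at least four, we shall see that $(H)$ holds for every wave.

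Our main result, Theorem \ref{main}, is the following. Assume $(H)$, and let
\[
\text{(i)}\ \ \sigma\ge0,\ s>1,\qquad\text{or}\qquad \text{(ii)}\ \ 0\le\sigma<1,\ s\ge0 .
\]
\emph{Then for all $\delta,K>0$ there are a smooth solution $u$ and a time $T$ such that}
\[
\|u(0)-\phi\|_{H^\sigma(\R)}<\delta,\qquad d_s(u(T))>K .
\]
In particular $\phi$ is unstable in $H^s(\R)$ for every $s\geq 0$ other than $s=1$. Among polynomial nonlinearities, an estimate like \eqref{kdvstab} is possible only for the integrable ones.

For KdV, spectral stability on the line is proved in \cite{BD}, linear stability in \cite{R}, and subharmonic stability in \cite{ND}. For \eqref{gkdv}, some waves are spectrally stable and others are not \cite{HK}. The closest instability result known to us is that of Jin, Liao and Lin \cite{JLL}, who showed that an unstable spectrum leads to nonlinear instability under localized perturbations. Our theorem needs no unstable spectrum, and the growth it produces is arbitrarily large. In this respect it resembles the results on growth of Sobolev norms for the Schr\"odinger equation on $\mathbb T^2$ in \cite{CKSTT,Ha,GHHMP}, although the resonances used here are different.

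The idea is as follows. A Bloch wave of large wave number $k$ can absorb a fixed co-periodic mode $\psi_\ell$ and move to a slightly larger wave number. On the line this resonance is exact, because the Floquet exponent varies continuously. As $k\to\infty$, its coefficient tends to the mean of $f''(\phi)\psi_\ell$, and $(H)$ provides modes for which this mean is not zero. Repeating the step gives a ladder, similar to the one in multiple Raman scattering. A virial inequality shows that energy climbs the ladder, and also that it descends it.

The three-wave ansatz is classical \cite{KRB,SU}. To justify it we use a modulated phase, and we combine a Duhamel estimate in a weak norm with an energy estimate. These devices come from \cite{DSSS,JNRZ}; see also \cite{R,BdR}. The Baire argument in the last section follows \cite{Ha}.

\begin{remark}
The range $s\le1\le\sigma$, which contains the energy space $\sigma=s=1$, is not covered. Nor do we claim pointwise instability: the solutions that we construct remain uniformly close to $\phi$ on $[0,T]$.
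\end{remark}

The paper is organized as follows. Section \ref{s2} reduces the problem to finding large amplification factors. Section \ref{s3} constructs the resonant ladder, and Section \ref{s4} studies the transfer of energy along it. The instability theorem and its applications are in Section \ref{s5}. Section \ref{s6} treats generic and subharmonic perturbations.

\medskip
\noindent\textbf{Notation.} Spaces are over $\R$ unless indicated otherwise, $H^\infty=\bigcap_mH^m$, and $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\R)$. The mean of a $2\pi$-periodic function $G$ is $\la G\ra$. We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ if also $b\lesssim a$. Solutions of \eqref{eq} are real and belong to $\phi+C^1([0,T];H^\infty)$.

\section{Linear and nonlinear amplification}\label{s2}

Since $\phi$ and its derivatives are bounded, the classical energy method \cite{K} applies to $v=u-\phi$ and gives two standard facts. First, each $v(0)\in H^\infty$ generates a unique maximal solution on an interval $[0,T^*)$, and $T^*<\infty$ only if $\|v\|_{H^2}$ is unbounded. Second, let $\tilde u-\phi$ stay in a bounded subset of $H^\infty$ on $[0,T]$, and let $m\geq2$. If $\tilde u_t-\partial_x\F(\tilde u)$ and $u(0)-\tilde u(0)$ are small enough in $H^m$, then $T^*>T$, and $\|u-\tilde u\|_{H^m}$ is bounded on $[0,T]$ by a constant times their size. We call this the \emph{perturbation property}.

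\begin{lemma}\label{cont}
If $T^*<\infty$, then $\|v\|_{H^1}$ is unbounded on $[0,T^*)$.
\end{lemma}
\begin{proof}
We follow \cite{K}. We have $v_t+v_{xxx}+\partial_x[N(x,v)]=0$ with $N=f(\phi+v)-f(\phi)-cv$. If $\|v\|_{H^1}$ is bounded, then $\|v_x\|_{L^\infty}^2\lesssim\|v_{xx}\|$. Put $I=\int N_{vv}v_xv_{xx}^2$. Integration by parts gives
\[
\frac{d}{dt}\int v_{xx}^2=-5I+O(1+\|v_{xx}\|^2),\qquad \frac{d}{dt}\int N_vv_x^2=-3I+O(1+\|v_{xx}\|^2).
\]
Gronwall's lemma, applied to $\int (v_{xx}^2-\frac53N_vv_x^2)$, bounds $\|v\|_{H^2}$.
\end{proof}

\begin{definition}\label{def}
The wave $\phi$ is unstable from $H^\sigma$ to $H^s$ if, for all $\delta,K>0$, there is a solution on some interval $[0,T]$ with
\begin{equation}\label{small}
\|u(0)-\phi\|_{H^\sigma}<\delta,\qquad \sup_{0\le t\le T}\|u(t)-\phi\|_{L^\infty}<\delta,
\end{equation}
and $d_s(u(T))>K$.
\end{definition}

\begin{lemma}\label{super}
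Let $\phi+v_1,\dots,\phi+v_J$ be solutions on $[0,T]$. For $R\in\mathbb N$ put $v^R=\sum_jv_j(t,x-2\pi jR)$, and let $u^R$ be the solution with datum $\phi+v^R(0)$. For large $R$ it exists on $[0,T]$. As $R\to\infty$, $u^R-\phi-v^R\to0$ in $C([0,T];H^\infty)$ and
\[
d_s(u^R(T))^2\to\sum_jd_s(\phi+v_j(T))^2 .
\]
\end{lemma}
\begin{proof}
The sets $v_j([0,T])$ are compact in every $H^m$. Hence the cross terms tend to zero in $H^m$, uniformly in $t$, and the perturbation property applies. The last limit is an equality for compactly supported functions and large $R$. The general case follows from $|d_s(\phi+v)-d_s(\phi+\tilde v)|\lesssim\|v-\tilde v\|_{H^s}$.
\end{proof}

\begin{proposition}\label{ampl}
Suppose that for all $\delta,\Lambda>0$ there is a solution satisfying \eqref{small} and $d_s(u(T))>\Lambda\|u(0)-\phi\|_{H^\sigma}$. Then $\phi$ is unstable from $H^\sigma$ to $H^s$.
\end{proposition}
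\begin{proof}
Take such a solution with $\delta/4$ in place of $\delta$. Choose $J$ with $\delta/4\le\sqrt J\,\|u(0)-\phi\|_{H^\sigma}\le\delta/2$, and apply Lemma \ref{super} to $J$ copies of it. For large $R$, the solution $u^R$ satisfies \eqref{small} and $d_s(u^R(T))>\Lambda\delta/4$.
\end{proof}

Next we consider the linearized flow. Let $P_0$ be the Fourier projection onto $|\xi|\le1/2$ and $\mathcal B=P_0L^2$. On $\mathcal B$ the norm $\|\cdot\|$ controls all $H^m$ and $W^{m,\infty}$ norms. Define
\[
\Pi z=\frac{P_0(\phi'z)}{\la\phi'^2\ra},\qquad [z]_j=\|\partial_x\Pi z\|+\|z-\phi'\,\Pi z\|_{H^j}.
\]
The map $\Pi$ is bounded from every $H^j$ to $\mathcal B$, and $\Pi(\theta\phi')=\theta$ for $\theta\in\mathcal B$. Since $\LL\phi'=0$,
\begin{equation}\label{gs}
\LL(\theta\phi')=-2\theta_x\phi''-\theta_{xx}\phi',\qquad (\LL(\theta\phi'),\varrho\phi')=\int\theta_x\varrho_x\phi'^2 .
\end{equation}
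Using also $\|\varrho-P_0\varrho\|\le2\|\varrho_x\|$, we obtain
\begin{equation}\label{semi}
[z]_j\lesssim\|z\|_{H^j},\qquad [\varrho\phi']_0\lesssim\|\varrho_x\|,\qquad \|\A z\|_{H^{j-3}}\lesssim[z]_j .
\end{equation}

\begin{lemma}\label{alt}
Either $\phi$ is unstable from $H^\sigma$ to $H^s$ for all $\sigma,s\ge0$, or there are $M,C>0$ such that
\begin{equation}\label{lin}
[e^{t\A}z]_{-M}\le C\|z\|_{H^{-2}}\qquad\text{for all }t\ge0,\ z\in H^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
Given a real $z\in L^2$, let $m_n=\min_r\|z-r\phi'\|_{L^2(I_n)}$, attained at $r_n$. Consecutive cells share a period, so $|r_{n+1}-r_n|\lesssim m_n+m_{n+1}$. The piecewise linear function $\varrho$ with $\varrho(2\pi n)=r_n$ satisfies $\|\varrho_x\|+\|z-\varrho\phi'\|\lesssim\|(m_n)\|_{\ell^2}$. By \eqref{semi} and Fatou's lemma,
\[
[z]_0\lesssim\|(m_n)\|_{\ell^2}\le\liminf_{\ve\to0}\ve^{-1}d_0(\phi+\ve z).
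\]
The solution with datum $\phi+\ve z_0$, $z_0\in H^\infty$, equals $\phi+\ve e^{t\A}z_0+O(\ve^2)$ on bounded time intervals. If the ratio $[e^{t\A}z_0]_0/\|z_0\|_{H^\sigma}$ is unbounded in $(t,z_0)$ for every $\sigma$, then Proposition \ref{ampl} and $d_s\ge d_0$ give the first alternative.

Otherwise $[e^{t\A}z]_0\lesssim\|z\|_{H^\sigma}$ for some $\sigma$. Fix an integer $m$ with $3m\ge\sigma+2$. For large $\lambda$, a Neumann series around $\lambda+\partial_x^3$ shows that $(\lambda-\A)^{-m}$ maps $H^{-2}$ to $H^{3m-2}$. By \eqref{semi}, $[(\lambda-\A)z]_{j-3}\lesssim[z]_j$. Writing $e^{t\A}=(\lambda-\A)^me^{t\A}(\lambda-\A)^{-m}$ gives \eqref{lin} with $M=3m$.
\end{proof}

\begin{lemma}\label{mean}
For every smooth, even, periodic $G$ there are a smooth periodic $Z_G$ and a constant $\lambda_G$ with $\A Z_G=G'+\lambda_G\phi'$. If \eqref{lin} holds, then
\begin{equation}\label{linphase}
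[e^{t\A}(\varrho\phi')]_{-M}\lesssim\|\varrho_x\|+t\|\varrho_{xx}\|,\qquad\varrho\in H^\infty,\ t\ge0.
\end{equation}
\end{lemma}
\begin{proof}
The periodic kernel of $\LL$ is spanned by the odd function $\phi'$ and possibly by one even function $y$. In the latter case, Sturm's separation theorem shows that $y$ has exactly one zero $x_0$ in $(0,\pi)$. Then $y\,(\phi-\phi(x_0))$ does not change sign, so $y$ is not orthogonal to both $1$ and $\phi$. In either case we can choose constants so that $G+C+\lambda_G\phi\perp\ker\LL$, and solve $\LL Z_G=G+C+\lambda_G\phi$.

Now take $G=2\phi''$, put $\tilde\varrho=\varrho(x+\lambda_Gt)$ and $z=\tilde\varrho\phi'+\tilde\varrho_xZ_G$. By \eqref{gs}, the terms in $\tilde\varrho_x$ cancel in $z_t-\A z$, so $\|z_t-\A z\|_{H^{-2}}\lesssim\|\varrho_{xx}\|$. Duhamel's formula, \eqref{semi} and \eqref{lin} give \eqref{linphase}.
\end{proof}

\section{Resonances of the operator $\partial_x\LL$}\label{s3}

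A Bloch function with exponent $\xi$ satisfies $\psi(x+2\pi)=e^{2\pi i\xi}\psi(x)$. We call $(\xi,\Omega)\in\R^2$ \emph{resonant} if $\A\psi=i\Omega\psi$ has a nonzero solution of this kind. Equivalently,
\[
\mathcal E(\xi,\Omega):=\det\big(\mathbf M(\Omega)-e^{2\pi i\xi}\big)=0,
\]
where $\mathbf M(\Omega)$ is the monodromy matrix of this third order equation. The function $\mathcal E$ is entire and not identically zero.

\begin{lemma}\label{bloch}
There is $k_*>0$ with the following properties. On the sector $|k|>k_*$, $|\arg k|<\pi/12$, there are a holomorphic function $\omega(k)=k^3+O(|k|)$ and a holomorphic family of periodic functions $Y_k=1+O(|k|^{-1})$, the latter estimate holding in every $C^m$, such that
\[
h_k=\frac{e^{ikx}Y_k}{ik},\quad \psi_k=h_k'\qquad\text{satisfy}\qquad \LL h_k'=i\omega(k)h_k,\quad \A\psi_k=i\omega(k)\psi_k .
\]
For real $k$, $\omega(k)$ and the Fourier coefficients of $Y_k$ are real. Put $\omega(-k)=-\omega(k)$ and $\psi_{-k}=\overline{\psi_k}$. Then, uniformly in $\xi\in\R$, all eigenvalues of large modulus of $\A$ on Bloch functions with exponent $\xi$ are algebraically simple and of the form $i\omega(k)$, $k\in\xi+\Z$.
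\end{lemma}
\begin{proof}
Normalize $\hat Y(0)=1$ and put $S_m=\sum_{m'}\hat q(m-m')(k+m')\hat Y(m')$. The equation for $h_k$ is
\[
\omega=k^3+S_0,\qquad \hat Y(m)=\frac{S_m}{\omega-(k+m)^3}\quad(m\ne0).
\]
In the sector, the roots $m$ of $3k^2+3km+m^2$ have arguments bounded away from $0$ and $\pi$. Hence $|\omega-(k+m)^3|\gtrsim|m|(|k|^2+m^2)$ if $\omega-k^3=O(|k|)$ and $|k|$ is large. The system is then a contraction for $Y$ in a small $H^1$-ball around $1$, with $\omega$ given by the first equation. Its solution is holomorphic in $k$, and $Y=1+O(|k|^{-1})$. The same formula gives this bound in higher norms. The coefficients $\hat q(m)$ are real because $q$ is even, which gives the reality.

For the last assertion, on Bloch functions we have
\begin{equation}\label{res}
\|\partial_xq\,(\lambda+\partial_x^3)^{-1}\|_{L^2\to L^2}\lesssim\sup_{k\in\xi+\Z}\frac{1+|k|}{|\lambda-ik^3|}.
\end{equation}
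So the large eigenvalues lie in the discs $|\lambda-ik^3|\le C|k|$, which are disjoint for large $|k|$. Deforming $q$ to $0$ shows that each of these discs contains exactly one eigenvalue, counted with multiplicity.
\end{proof}

By Cauchy's estimates, $\omega'=3k^2+O(1)$ and $\omega''=6k+O(1/k)$ for real $k$. After increasing $k_*$, the function $\omega$ is increasing and strictly convex on $[k_*,\infty)$, and for large $\Omega$
\begin{equation}\label{rescond}
(\xi,\Omega)\text{ is resonant}\iff\omega^{-1}(\Omega)-\xi\in\Z .
\end{equation}
Since $\A^*=-\LL\partial_x$, the adjoint eigenfunction associated with $\psi_k$ is $h_k$. For real $k$,
\[
\la\psi_k\overline{h_k}\ra=i\nu(k),\qquad \nu(k):=k^{-2}\sum_m(k+m)\hat Y_k(m)^2=k^{-1}+O(|k|^{-2}),
\]
and $\nu$ is holomorphic in the sector. Also $\overline{\psi_k(x)}=\psi_k(-x)$, so $|\psi_k|^2$ is even.

The next lemma is the only place where $(H)$ is used.

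\begin{lemma}\label{good}
If $(H)$ holds, then $\la g\psi_\ell\ra\ne0$ for infinitely many integers $\ell>0$.
\end{lemma}
\begin{proof}
We work with periodic functions. Let $Q_m$ be the spectral projection of $\A$ for the disc $|\lambda|<(m+\frac12)^3$. By \eqref{res}, $(\lambda-\A)^{-1}=O(m^{-2})$ on its boundary. For smooth $z$ it follows that
\[
Q_mz-z=\frac1{2\pi i}\oint(\lambda-\A)^{-1}\A z\,\frac{d\lambda}{\lambda}\to0 .
\]
Suppose that $\la g\psi_\ell\ra=0$ for all $|\ell|>m_0$, with $m_0$ large. Then $\la gz\ra=\la g\,Q_{m_0}z\ra$. Since $Q_{m_0}$ has finite rank, $\mathsf P(\A)Q_{m_0}=0$ for a nonzero polynomial $\mathsf P$. Hence $\la g\,\mathsf P(\A)z\ra=0$ for all smooth $z$, that is, $\mathsf P(-\LL\partial_x)g=0$. This contradicts $(H)$.
\end{proof}

Let $\mathcal E_0$ be the lowest nonzero homogeneous term in the Taylor series of $\mathcal E$ at the origin. The polynomial $\mathcal E_0(1,\cdot)$ has finitely many roots. We can therefore fix, once and for all, an integer $\ell>k_*+1$ so large that \eqref{rescond} holds for $\Omega\ge\omega(\ell)$, and such that
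\begin{equation}\label{ell}
\la g\psi_\ell\ra\ne0,\qquad \mathcal E_0(1,\omega'(\ell))\ne0 .
\end{equation}

For large $k$ in a slightly smaller sector, the equation
\begin{equation}\label{triad}
\omega(k+\xi)=\omega(k)+\omega(\ell+\xi)
\end{equation}
has a unique small solution $\xi(k)=\omega(\ell)/(3k^2)+O(|k|^{-4})$, which is holomorphic. For real $k$ it is positive and strictly decreasing. With $\xi=\xi(k)$, define
\[
\Gamma(k)=\la g(x)\,\psi_k(x)\,\psi_{\ell+\xi}(x)\,\psi_{k+\xi}(-x)\ra,\qquad
\gamma(k)^2=\frac{\Gamma(k)^2}{\nu(k)\nu(k+\xi)\nu(\ell+\xi)} .
\]
These functions are holomorphic, and real for real $k$. By Lemma \ref{bloch}, $\Gamma(k)=\la g\psi_\ell\ra+O(|k|^{-1})$. Thus $\gamma(k)^2=c_0k^2+O(|k|)$ with $c_0>0$, and $(\gamma^2)'=2c_0k+O(1)$ for real $k$.

Given a large real $k_0$, we define the \emph{ladder}
\[
\xi_j=\xi(k_j),\qquad k_{j+1}=k_j+\xi_j,\qquad \ell_j=\ell+\xi_j,\qquad\gamma_j=|\gamma(k_j)| .
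\]
Then $k_j+\ell_j\equiv k_{j+1}\pmod1$ and $\omega(k_j)+\omega(\ell_j)=\omega(k_{j+1})$. Uniformly in $k_0$ and $j$,
\begin{equation}\label{sizes}
k_j^3-k_0^3\simeq j,\qquad\gamma_j\simeq k_j,\qquad \Delta_j:=\gamma_j^2-\gamma_{j-1}^2\simeq k_j^{-1}\quad(j\ge1).
\end{equation}

\begin{lemma}\label{nonres}
For all large $k_0$ outside a countable set, the numbers $\pm k_j,\pm\ell_j$, $j\geq0$, are distinct modulo $1$. Moreover, if $k,k'$ are among them and $(k+k',\omega(k)+\omega(k'))$ is resonant, then $k+k'=0$ or, up to order and a common sign, $(k,k')$ is one of
\[
(k_j,\ell_j),\qquad(k_{j+1},-\ell_j),\qquad(k_{j+1},-k_j).
\]
\end{lemma}
\begin{proof}
For fixed indices, all quantities are real analytic functions of $k_0$ on a half-line. A nonconstant analytic function takes integer values only on a countable set. As $k_0\to\infty$, the functions $k_i+k_j$ and $k_i\pm\ell_j$ are unbounded, while $k_j-k_i$ $(i\ne j)$ is nonzero and tends to $0$. Also $0<\xi_j<1/4$ and the $\xi_j$ are distinct. This gives the first assertion. For the second there are four cases.

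(a) \emph{The pair $(k_i,k_j)$.} The function $\omega^{-1}(\omega(k_i)+\omega(k_j))-k_i-k_j\sim(2^{1/3}-2)k_0$ is not constant, so \eqref{rescond} fails outside a countable set.

(b) \emph{The pairs $(k_i,\pm\ell_j)$.} The number $\omega^{-1}(\omega(k_i)\pm\omega(\ell_j))-k_i\mp\xi_j$ has modulus less than $1$, so at a resonance it vanishes. For the upper sign this means
\[
\omega(k_i+\xi_j)-\omega(k_i)=\omega(\ell_j)=\omega(k_j+\xi_j)-\omega(k_j),
\]
and strict convexity gives $i=j$. For the lower sign we find in the same way $k_i-\xi_j=k_j$, that is, $i=j+1$.

(c) \emph{The pairs $(\ell_i,\ell_j)$, and $(k_j,-k_i)$ with $j\ge i+2$.} Here the exponent is $\Xi=\sum\xi_l$ modulo $1$ and the frequency is $\Omega=\sum\omega(\ell+\xi_l)$, where the sums have $m\ge2$ terms. Let $k'=\omega^{-1}(m\omega(\ell))>\ell$. As $k_0\to\infty$ we have $0<\Xi\to0$ and
\[
\omega^{-1}(\Omega)-\Xi=k'+\Big(\frac{\omega'(\ell)}{\omega'(k')}-1+o(1)\Big)\Xi .
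\]
This is not constant, because $\omega'(\ell)<\omega'(k')$.

(d) \emph{The pair $(\ell_i,-\ell_j)$, $i\ne j$.} Now $\Xi=\xi_i-\xi_j\neq0$ and $\Omega=\omega(\ell_i)-\omega(\ell_j)$. As $k_0\to\infty$, $\Xi\to0$ and $\Omega/\Xi\to\omega'(\ell)$. By \eqref{ell}, $\mathcal E(\Xi,\Omega)\ne0$ for large $k_0$. Being analytic in $k_0$, it has at most countably many zeros.
\end{proof}

From now on $k_0$ is chosen as in Lemma \ref{nonres}.

\section{Transfer of energy along the ladder}\label{s4}

We keep the modes $k_0,\dots,k_n$ and $\ell_0,\dots,\ell_{n-1}$. As we shall see in Section \ref{s5}, their normalized amplitudes $b_0,\dots,b_n$ and $a_0,\dots,a_{n-1}$ obey the real system
\begin{equation}\label{toy}
\dot b_j=\gamma_{j-1}a_{j-1}b_{j-1}-\gamma_ja_jb_{j+1},\qquad \dot a_j=-\gamma_jb_jb_{j+1},
\end{equation}
with the convention $a_{-1}=a_n=0$. The square of the $H^s$ norm corresponds to
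\[
\N_s=\sum_jk_j^{2s+1}b_j^2+\sum_ja_j^2 .
\]
The quantities $\beta_j=b_j^2-a_j^2+a_{j-1}^2$ and $\sum b_j^2$ are conserved, and
\begin{equation}\label{MR}
a_j^2=\sum_{i\le j}(b_i^2-\beta_i).
\end{equation}
Hence all solutions are global. The system is invariant under $(\tau,a,b)\mapsto(-\tau,-a,b)$.

\begin{lemma}\label{virial}
Let $V=\sum_ja_j^2$ and $\Delta_0=0$. Then
\[
\tfrac12\ddot V\le\sum_{j=0}^nb_j^2\big(\gamma_j^2\beta_j-\Delta_ja_{j-1}^2\big).
\]
\end{lemma}
\begin{proof}
Put $J_j=\gamma_ja_j$, so that $\frac12\dot V=-\sum J_jb_jb_{j+1}$. On differentiating again, the terms $J_jJ_{j+1}b_jb_{j+2}$ cancel in pairs, and
\[
\tfrac12\ddot V=\sum_{j=0}^{n-1}\gamma_j^2b_j^2b_{j+1}^2+\sum_{j=0}^nb_j^2(J_{j-1}^2-J_j^2).
\]
Since $\gamma_j$ increases, the first sum is at most $\sum_{j=0}^n\gamma_j^2b_j^4$. Finally, $J_{j-1}^2-J_j^2=\gamma_j^2(\beta_j-b_j^2)-\Delta_ja_{j-1}^2$.
\end{proof}

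\begin{proposition}\label{cascade}
Let either $\sigma\ge0$ and $s>1$, or $0\le\sigma<1$ and $s\ge0$. For every $\Lambda>0$ there are $k_0$, $n$, a solution of \eqref{toy} and $\tau_*>0$ such that $\N_s(\tau_*)>\Lambda\,\N_\sigma(0)$.
\end{proposition}
\begin{proof}
\emph{The case $s>1$.} Fix $k_0$ and let $n=2m\to\infty$, so that $k_m^3\simeq k_n^3\simeq n$. Take
\[
b_0(0)=1,\qquad b_j(0)=0\ \ (j\ge1),\qquad a_j(0)^2=2\min\{1,(n-j)/m\}.
\]
Then $\sum b_j^2=1$, $\beta_0=-1$, $\beta_j=0$ for $1\le j\le m$, and $\beta_j=2/m$ for $j>m$. By \eqref{MR}, $a_j^2\ge1$ at all times for $0\le j\le m$. Let $S=\sum_{j>m}b_j^2$. Lemma \ref{virial} and \eqref{sizes} give
\[
\tfrac12\ddot V\le k_n^{-1}\big(-c_1(1-S)+C_1S\big),
\]
with $c_1,C_1>0$ independent of $n$. Since $V\ge0$, the right-hand side cannot stay below $-c_1/(2k_n)$ for all positive times. Hence $S(\tau_*)\ge c_1/(2c_1+2C_1)$ for some $\tau_*>0$. It follows that $\N_s(\tau_*)\gtrsim n^{(2s+1)/3}$, whereas $\N_\sigma(0)\le k_0^{2\sigma+1}+2n$. The ratio tends to infinity.

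\emph{The case $\sigma<1$.} Let $\eta>0$ be small, then let $k_0$ be large and $n=\lfloor\eta k_0^3\rfloor$. By \eqref{sizes}, $k_j=k_0(1+O(\eta))$ and $\gamma_j=\gamma_0(1+O(\eta))$. Take
\[
b_j(0)=n^{-1/2},\qquad a_j(0)=\eta\,\min\{1,(n-j)/(\eta n)\}^{1/2}.
\]
Then $\beta_j\le(1+\eta)/n$ and $\sum b_j^2=1+1/n$. Therefore
\[
V(0)=\eta^2n(1+O(\eta)),\qquad\dot V(0)=-2\gamma_0\eta(1+O(\eta)),\qquad \ddot V\le\frac{2\gamma_0^2}{n}(1+O(\eta)),
\]
the last by Lemma \ref{virial}. At $\tau_*=\eta n/\gamma_0$ this gives $V(\tau_*)\le\eta^2n(1-2+1+O(\eta))=O(\eta^3n)$. Now reverse time. For the reversed solution,
\[
\N_\sigma(0)\lesssim k_0^{2\sigma+1}+\eta^4k_0^3,\qquad \N_s(\tau_*)\gtrsim\eta^3k_0^3 .
\]
Since $2\sigma+1<3$, the ratio is as large as we wish.
\end{proof}

\section{Approximation and nonlinear instability}\label{s5}

Fix a ladder, a solution $(a^0,b^0)$ of \eqref{toy} and a time $\tau_*$. Let $\mathcal K$ be the finite set of the wave numbers $\pm k_j,\pm\ell_j$ involved. Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[-2,2]$.

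Consider the system for real functions of $(\tau,X)$ obtained from \eqref{toy} by the replacements
\[
\dot b_j\to\partial_\tau b_j-\mu\omega'(k_j)\partial_Xb_j,\qquad \dot a_j\to\partial_\tau a_j-\mu\omega'(\ell_j)\partial_Xa_j,
\]
with datum $\chi(X)(a^0,b^0)(0)$. For $\mu=0$ it has a global smooth solution with compact support in $X$. That function solves the system with $\mu>0$ up to an error $O(\mu)$, and the linear part generates isometries of $H^m$. By Gronwall's lemma, for small $\mu>0$ there is a solution in $H^\infty$ on $[0,\tau_*]$. By finite speed of propagation, it equals $(a^0,b^0)(\tau)$ for $|X|\le1$. We fix such a $\mu$ and put
\[
B_{k_j}=\frac{b_j}{\sqrt{\nu(k_j)}},\qquad B_{\ell_j}=\pm\frac{i\,a_j}{\sqrt{\nu(\ell_j)}},\qquad B_{-k}=\overline{B_k},
\]
where the sign is that of $\Gamma$. Define
\[
v_1=\sum_{k\in\mathcal K}B_k(\ve t,\mu\ve x)\,e^{i\omega(k)t}\psi_k(x),\qquad 0\le t\le T:=\tau_*/\ve .
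\]
In the next two statements the constants may depend on everything fixed so far, but not on $\ve$.

\begin{lemma}\label{app}
There is a real function $u_a=\phi+\ve v_1+\ve^2v_2$ such that
\[
\partial_tu_a-\partial_x\F(u_a)=\varrho\phi'+r,
\]
and, for every $m$ and $0\le t\le T$,
\[
\|u_a-\phi\|_{W^{m,\infty}}+\|\partial_tu_a\|_{W^{m,\infty}}\lesssim\ve,\qquad \|v_2\|_{H^m}\lesssim\ve^{-1/2},
\]
\[
\|\partial_x^m\varrho\|\lesssim\ve^{m+3/2},\qquad\|r\|_{H^m}\lesssim\ve^{5/2}.
\]
\end{lemma}
\begin{proof}
The perturbation satisfies $v_t=\A v-\frac12\partial_x(gv^2)+O(v^3)$. We treat $\tau=\ve t$ and $X=\mu\ve x$ as independent variables. The terms of order $\ve$ cancel. At order $\ve^2$ we need
\begin{equation}\label{v2}
(\partial_t-\A)v_2=-\sum_k\big(\partial_\tau B_k\,\psi_k-\mu\,\partial_XB_k\,\A_1\psi_k\big)e^{i\omega(k)t}-\tfrac12\partial_x(gv_1^2),
\end{equation}
where $\A_1=-3\partial_x^2+q$. Each term on the right is a function of $(\tau,X)$ times $e^{i\Omega t}$ times a Bloch function with some exponent $\xi$. If $(\xi,\Omega)$ is not resonant, we invert $i\Omega-\A$. By Lemma \ref{nonres}, two kinds of terms remain.

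The first kind has $(\xi,\Omega)=(k,\omega(k))$ with $k\in\mathcal K$. We can solve for these terms if their sum is orthogonal to $h_k$. Differentiating $\A\psi_k=i\omega(k)\psi_k$ in $k$ shows that $\A_1\psi_k-\omega'(k)\psi_k$ lies in the range of $\A-i\omega(k)$. Also $-\la\partial_x(gG)\overline{h_k}\ra=\la gG\overline{\psi_k}\ra$ for Bloch functions $G$ with exponent $k$. With $D_k=\partial_\tau-\mu\omega'(k)\partial_X$, the solvability conditions are therefore
\begin{align*}
i\nu(k_j)D_{k_j}B_{k_j}&=\Gamma(k_{j-1})B_{\ell_{j-1}}B_{k_{j-1}}+\Gamma(k_j)\overline{B_{\ell_j}}B_{k_{j+1}},\\
i\nu(\ell_j)D_{\ell_j}B_{\ell_j}&=\Gamma(k_j)\overline{B_{k_j}}B_{k_{j+1}},
\end{align*}
where absent modes are zero. These are exactly the equations satisfied by $(a,b)$.

The second kind consists of the terms $-|B_k|^2G_k'$, where $k\in\mathcal K$ is positive and $G_k=g|\psi_k|^2$ is even and periodic. We add $|B_k|^2Z_{G_k}$ to $v_2$, using Lemma \ref{mean}. This leaves the residual $\varrho\phi'$ with $\varrho=-\ve^2\sum_{k>0}\lambda_{G_k}|B_k|^2$.

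All other terms in the residual carry a factor $\ve^3$ and a function in $H^\infty$ evaluated at $\mu\ve x$, whose $L^2$ norm is $O(\ve^{-1/2})$. The estimates follow.
\end{proof}

\begin{proposition}\label{approx}
Assume \eqref{lin}. For small $\ve$, the solution with $u(0)=u_a(0)$ exists on $[0,T]$, and there
\begin{equation}\label{final}
u=\phi+\ve v_1+\theta\phi'+O_{L^2}(\ve^{3/2}),\qquad \|\theta_x\|\lesssim\ve^{3/2},\qquad \|u-\phi\|_{L^\infty}\lesssim\ve,\qquad\|u-\phi\|\lesssim\ve^{1/2}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the phase.} We look for $\theta(t)\in\mathcal B$ with $\theta(0)=0$ such that
\[
w(y,t):=u(y-\theta(y,t),t)-u_a(y,t)\qquad\text{satisfies}\qquad\Pi w=0 .
\]
Put $\er=\|w\|_{H^1}+\|\theta_y\|$. We work on a time interval where $\er\le\ve$. Let $D=(1-\theta_y)^{-1}\partial_y$, and let $\F_\theta$ be $\F$ with $\partial_x$ replaced by $D$. Equation \eqref{eq} becomes
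\begin{equation}\label{m1}
\mathcal S(u_a+w)=0,\qquad \mathcal S(\tilde u):=\tilde u_t+\theta_tD\tilde u-D\F_\theta(\tilde u).
\end{equation}
The condition $\Pi w_t=0$ reads
\[
\Pi\big(\theta_t\,D(u_a+w)\big)=\Pi\big(D\F_\theta(u_a+w)-\partial_tu_a\big).
\]
The left-hand side is $(I+O(\ve))\theta_t$, because $\Pi(\theta_t\phi')=\theta_t$. As $u$ is smooth, this is an ordinary differential equation in $\mathcal B$ with a locally Lipschitz right-hand side, and we use it to define $\theta$. Lemma \ref{app} gives
\begin{equation}\label{m2}
\|\theta_t\|\lesssim\er+\ve^{3/2}.
\end{equation}
In particular $\|u-\phi\|_{H^1}$ is bounded. By Lemma \ref{cont}, both $u$ and $\theta$ can be continued as long as $\er\le\ve$ and $t\le T$.

\emph{Step 2: a weak estimate.} Put $\zeta=\theta\phi'$, $\rho_0=\zeta_t-\A\zeta$ and $\rho=\mathcal S(u_a)$. By \eqref{gs}, the part of $\F_\theta(\phi)$ that is linear in $\theta$ is $\LL\zeta$. The operator $\mathcal S$ involves only derivatives of $\theta$, and these are $O(\ve)$ in $W^{m,\infty}$. Hence Lemma \ref{app} and \eqref{m2} give
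\begin{equation}\label{m3}
\|\rho-\rho_0-\varrho\phi'\|_{H^2}\lesssim\ve\er+\ve^{5/2},\qquad\|\rho\|_{H^2}\lesssim\er+\ve^{3/2}.
\end{equation}
Similarly, since $\|w\|_{L^\infty}\lesssim\ve$,
\[
\|\mathcal S(u_a+w)-\mathcal S(u_a)-(w_t-\A w)\|_{H^{-2}}\lesssim\ve\er .
\]
By \eqref{m1}, the function $z=w+\zeta$ therefore satisfies
\begin{equation}\label{m4}
z_t-\A z=N-\varrho\phi',\qquad z(0)=0,\qquad\|N\|_{H^{-2}}\lesssim\ve\er+\ve^{5/2}.
\end{equation}
Note that $\Pi z=\theta$. Duhamel's formula, \eqref{lin} and \eqref{linphase} yield, for $t\le T$,
\begin{equation}\label{m5}
\|\theta_y\|+\|w\|_{H^{-M}}=[z]_{-M}\lesssim\ve^{3/2}+\ve\int_0^t\er\,dt' .
\end{equation}

\emph{Step 3: recovery of the lost derivatives.} Return to the variable $x=y-\theta(y,t)$, and define $U(x,t)=u_a(y,t)$ and $e=u-U$. Then $e(x,t)=w(y,t)$ and $U_t-\partial_x\F(U)=\rho(y,t)$. Also $\|U_t\|_{L^\infty}\lesssim\ve$. With $W'=f$, let
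\[
E=\int\Big(\tfrac12e_x^2+\tfrac c2e^2-W(U+e)+W(U)+f(U)e\Big)dx .
\]
Since $e_t=\partial_x(\F(u)-\F(U))-\rho$, we have
\[
\dot E=-\int\rho\,\big(\F(u)-\F(U)\big)\,dx-\int U_t\big(f(u)-f(U)-f'(U)e\big)\,dx .
\]
The last integral is $O(\ve\er^2)$. In the variable $y$, the first integral is $(\LL\rho,w)+O(\ve\er\|\rho\|_{H^1})$. By \eqref{gs}, $\|\LL(\varrho\phi')\|\lesssim\ve^{5/2}$. Thus \eqref{m3} gives
\[
\dot E=-(\LL\rho_0,w)+O(\ve\er^2+\ve^{5/2}\er).
\]
To remove the leading term, let $E_1=(\LL\zeta,w)+\frac12(\LL\zeta,\zeta)$. By \eqref{gs}, $|E_1|\lesssim\|\theta_y\|\,\|w\|+\|\theta_y\|^2$ and $\|\LL\zeta\|_{H^2}\lesssim\|\theta_y\|$. By \eqref{m4}, $w_t=\A w-\rho_0+N-\varrho\phi'$. As $\LL\partial_x\LL$ is skew-symmetric,
\[
\dot E_1=(\LL\rho_0,w)+(\LL\zeta,N)-\int\theta_y\varrho_y\phi'^2\,dy=(\LL\rho_0,w)+O(\ve\er^2+\ve^{5/2}\er).
\]
Since $E$ and $E_1$ vanish at $t=0$, we conclude that $E+E_1\le C\ve^3+C\ve\int_0^t\er^2\,dt'$.

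\emph{Step 4: conclusion.} We have $E\ge\frac14\|w_y\|^2-C\|w\|^2$. Interpolating $L^2$ between $H^1$ and $H^{-M}$, we obtain
\[
\er^2\le C(E+E_1)+C'\big(\|\theta_y\|^2+\|w\|_{H^{-M}}^2\big).
\]
Together with \eqref{m5}, this gives $\er^2\lesssim\ve^3+\ve\int_0^t\er^2\,dt'$, and so $\er\lesssim\ve^{3/2}$. For small $\ve$ this improves the assumption $\er\le\ve$, and the estimate holds on all of $[0,T]$.

By \eqref{m2}, $\|\theta\|\lesssim\ve^{1/2}$, and then $\|\theta\|_{L^\infty}\lesssim(\|\theta\|\|\theta_y\|)^{1/2}\lesssim\ve$. Expanding $u(x)=(u_a+w)(y)$ around $y=x$ gives \eqref{final}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $f$ be smooth and let $\phi$ be a nonconstant periodic traveling wave of \eqref{gkdv} satisfying $(H)$. Then $\phi$ is unstable from $H^\sigma$ to $H^s$, in the sense of Definition \ref{def}, in each of the following cases:
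\begin{itemize}
\item[(i)] $\sigma\ge0$ and $s>1$;
\item[(ii)] $0\le\sigma<1$ and $s\ge0$.
\end{itemize}
\end{theorem}
\begin{proof}
By Lemma \ref{alt} we may assume \eqref{lin}. Take a solution of \eqref{toy} from Proposition \ref{cascade}, and let $u$ be the corresponding solution in Proposition \ref{approx}. Below, $C_2,c_2,c_3$ are positive constants that depend only on $f,\phi,\ell,\chi,\sigma,s$, and not on the ladder. The quantities $\N_s$ refer to $(a^0,b^0)$.

The elements of $\mathcal K$ are distinct modulo $1$, so the terms of $v_1(0)$ are asymptotically orthogonal in $H^\sigma$ as $\ve\to0$. Since $\nu(k)\simeq1/k$,
\begin{equation}\label{upper}
\limsup_{\ve\to0}\ \frac\mu\ve\,\|u(0)-\phi\|_{H^\sigma}^2\le C_2\,\N_\sigma(0).
\end{equation}

Next we bound $d_s(u(T))$ from below. In $H^s(I_0)$, the distance from $\psi_k$ to $\mathbb C\phi'$ is at least $2c_2|k|^s$. For large $|k|$ this follows by testing against $e^{ikx}$ times a bump function, and for bounded $|k|$ by compactness. The functionals that are continuous on $L^2(I_0)$ are dense in the dual of $H^s(I_0)$. Hence there is an orthogonal projection $S$ of finite rank in $H^s(I_0)$, continuous on $L^2(I_0)$, with
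\[
S\phi'=0,\qquad\|S\psi_k\|_{H^s(I_0)}\ge c_2|k|^s\quad(k\in\mathcal K).
\]
We claim that
\begin{equation}\label{cell}
\inf_r\|\phi+v-\phi(\cdot+r)\|_{H^s(I_0)}\ge\|Sv\|_{H^s(I_0)}-C_S\|v\|_{L^2(I_0)}^2 .
\end{equation}
Indeed, let $|r|\le\pi$ and let $d$ be the norm on the left. Then $|r|\lesssim d+\|v\|_{L^2(I_0)}$, and $\|Sv\|_{H^s(I_0)}\le d+Cr^2$ because $S\phi'=0$. If $d\le\|Sv\|_{H^s(I_0)}$, it follows that $|r|\le C_S'\|v\|_{L^2(I_0)}$. This proves \eqref{cell}.

Apply \eqref{cell} to $v=u(T,\cdot+2\pi j)-\phi$ for each cell $I_j$ contained in $|x|\le1/(\mu\ve)$. By \eqref{final}, the quadratic terms are $O(\ve^{3/2})$ in $\ell^2_j$. So is the contribution of $\theta\phi'$, since $S$ annihilates $\theta(2\pi j)\phi'$. On these cells the envelopes $B_k$ are constant, and
\[
v_1(T,x+2\pi j)=\sum_{k\in\mathcal K}B_k(\tau_*,0)\,e^{i\omega(k)T}e^{2\pi ijk}\psi_k(x).
\]
There are asymptotically $1/(\pi\mu\ve)$ such cells. When we sum $\|Sv_1(T,\cdot+2\pi j)\|^2_{H^s(I_0)}$ over them, the cross terms stay bounded, because the exponents are distinct modulo $1$. Therefore
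\begin{equation}\label{lower}
\liminf_{\ve\to0}\ \frac\mu\ve\,d_s(u(T))^2\ge c_3\,\N_s(\tau_*).
\end{equation}
The ratio $\N_s(\tau_*)/\N_\sigma(0)$ can be taken arbitrarily large. For each choice of the ladder, \eqref{small} holds when $\ve$ is small. So \eqref{upper} and \eqref{lower} give the hypothesis of Proposition \ref{ampl}, and the theorem follows.
\end{proof}

\subsection{Applications}

We now verify $(H)$ for the usual nonlinearities.

\begin{corollary}\label{poly}
The conclusions of Theorem \ref{main} hold
\begin{itemize}
\item[(a)] for every nonconstant periodic traveling wave, if $f$ is a polynomial of degree $p\ge4$;
\item[(b)] for every positive nonconstant periodic traveling wave, if $f(u)=u^p$ with real $p>2$, $p\ne3$.
\end{itemize}
\end{corollary}
\begin{proof}
In case (b) we may modify $f$ away from the range of $\phi$ to make it smooth on $\R$, in view of \eqref{small}. Integrating \eqref{ode} gives $\phi'^2=R(\phi)$, where $R$ is a finite sum of powers with leading term $ru^{p+1}$, $r\ne0$. Then $\phi''=\frac12R'(\phi)$ and $q=\frac12R''(\phi)$. For functions $G$ of $\phi$,
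\begin{align*}
\LL\partial_xG&=-\phi'\big(RG'''+\tfrac32R'G''\big),\\
\partial_x(\phi'G)&=RG'+\tfrac12R'G,\\
\LL G&=-RG''-\tfrac12R'G'+\tfrac12R''G .
\end{align*}
Consequently, $(\LL\partial_x)^2$ maps a finite sum of powers of $\phi$ with leading term $\phi^m$ to another such sum. The new leading term is
\[
r^3\,m(m-1)\Big(m+\frac{3p-1}2\Big)\Big(m+\frac{3p-3}2\Big)\Big(m+\frac{3p-5}2\Big)(m+3p-2)\,\phi^{m+3p-3},
\]
and its coefficient is nonzero if $m>0$ and $m\ne1$. The leading exponent of $g$ is $p-2$, which is positive and different from $1$. All later exponents exceed $3$. Hence the functions $(\LL\partial_x)^{2j}g$ have strictly increasing leading exponents. As the range of $\phi$ is an interval, they are linearly independent.
\end{proof}

\begin{remark}
Part (a) covers the generalized KdV equation $u_t+u^ju_x+u_{xxx}=0$ for every integer $j\ge3$. In particular it covers all the waves of this equation that are orbitally stable under co-periodic perturbations by \cite{ANP,J}. Part (b) covers the small waves with $2<p<3$ that are spectrally stable on the line by \cite{HK}. For KdV the conclusion is false, by \eqref{kdvstab}.
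\end{remark}

\section{Extensions to generic and subharmonic perturbations}\label{s6}

The unstable perturbations can be placed far away from any given one. This leads to unbounded growth.

\begin{theorem}\label{generic}
Assume $(H)$. There is a dense $G_\delta$ subset of $H^\infty(\R)$ such that, for $v_0$ in this set, the solution with datum $\phi+v_0$ either blows up in finite time or satisfies
\[
\limsup_{t\to\infty}d_s(u(t))=\infty\qquad\text{for every }s>1 .
\]
\end{theorem}
\begin{proof}
Let $\mathcal O_0$ be the interior of the set of data with $T^*<\infty$. For $j\in\mathbb N$, let $\mathcal O_j$ be the set of data with $d_{1+1/j}(u(t))>j$ for some $t<T^*$. It is open by the perturbation property.

A nonempty open set that is not contained in $\mathcal O_0$ contains a datum with a global solution. It also contains an $H^\sigma$-ball of $H^\infty$ around that datum, for some $\sigma$. By Theorem \ref{main}(i) and Lemma \ref{super}, this ball meets $\mathcal O_j$. So $\mathcal O_0\cup\mathcal O_j$ is open and dense, and Baire's theorem applies to the intersection over $j$.
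\end{proof}

\begin{remark}
For the defocusing nonlinearity $f(u)=-u^5$, blow-up does not occur. The functional $E$ of Step 3, taken with $U=\phi$, is conserved and gives $\|v_x\|^2+\|v\|_{L^6}^6\lesssim1+\|v\|^2$. Also $\frac d{dt}\|v\|^2\lesssim\|v\|^2+\|v\|_{L^6}^6$, so Lemma \ref{cont} applies. Thus a generic smooth localized perturbation of any nonconstant periodic wave of this equation is global and unbounded in $H^s$, for every $s>1$.
\end{remark}

Finally, orbital stability under subharmonic perturbations cannot be uniform in the period.

\begin{theorem}
Assume $(H)$, let $(\sigma,s)$ be as in Theorem \ref{main}, and let $\delta,K>0$. There is $T>0$ such that, for every sufficiently large integer $R$, some smooth $2\pi R$-periodic solution satisfies
\[
\|u(0)-\phi\|_{H^\sigma(\R/2\pi R\Z)}<\delta,\qquad\inf_{r\in\R}\|u(T)-\phi(\cdot+r)\|_{H^s(\R/2\pi R\Z)}>K .
\]
\end{theorem}
\begin{proof}
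Take a solution $\phi+v$ from Theorem \ref{main}, with a smaller $\delta$ and a larger $K$. Multiply $v$ by $\chi_1(x/R)$, where $\chi_1\in C_c^\infty(-\pi,\pi)$ equals $1$ near $0$, and extend the result periodically. Adding $\phi$, we obtain an approximate solution on $[0,T]$ whose error tends to zero in every $H^m(\R/2\pi R\Z)$ as $R\to\infty$. The perturbation property holds on these circles with constants independent of $R$. For the resulting exact solution, the sum in \eqref{dist} over $R$ consecutive cells tends to $d_s(\phi+v(T))^2$. This sum is at most a fixed multiple of the square of the orbital distance in the statement.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANP} G. Alves, F. Natali and A. Pastor, \emph{Sufficient conditions for orbital stability of periodic traveling waves}, J. Differential Equations 267 (2019).

\bibitem{ABS} J. Angulo, J. L. Bona and M. Scialom, \emph{Stability of cnoidal waves}, Adv. Differential Equations 11 (2006).

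\bibitem{Be} T. B. Benjamin, \emph{Lectures on nonlinear wave motion}, Lectures in Appl. Math. 15, Amer. Math. Soc., 1974.

\bibitem{BMR} S. Benzoni-Gavage, C. Mietka and L. M. Rodrigues, \emph{Stability of periodic waves in Hamiltonian PDEs of either long wavelength or small amplitude}, arXiv:1710.03936.

\bibitem{BD} N. Bottman and B. Deconinck, \emph{KdV cnoidal waves are spectrally stable}, Discrete Contin. Dyn. Syst. 25 (2009).

\bibitem{BdR} E. Bukieda and B. de Rijk, \emph{Nonlinear stability of periodic waves in the Korteweg--de Vries equation under localized perturbations}, arXiv:2607.08401.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

\bibitem{DSSS} A. Doelman, B. Sandstede, A. Scheel and G. Schneider, \emph{The dynamics of modulated wave trains}, Mem. Amer. Math. Soc. 199 (2009).

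\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero and M. Procesi, \emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. 25 (2023).

\bibitem{Ha} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).

\bibitem{HK} M. H\u{a}r\u{a}gu\c{s} and T. Kapitula, \emph{On the spectra of periodic waves for infinite-dimensional Hamiltonian systems}, Phys. D 237 (2008).

\bibitem{JLL} J. Jin, S. Liao and Z. Lin, \emph{Nonlinear modulational instability of dispersive PDE models}, Arch. Ration. Mech. Anal. 231 (2019).

\bibitem{J} M. A. Johnson, \emph{Nonlinear stability of periodic traveling wave solutions of the generalized Korteweg--de Vries equation}, SIAM J. Math. Anal. 41 (2009).

\bibitem{JNRZ} M. A. Johnson, P. Noble, L. M. Rodrigues and K. Zumbrun, \emph{Behavior of periodic solutions of viscous conservation laws under localized and nonlocalized perturbations}, Invent. Math. 197 (2014).

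\bibitem{K} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8, Academic Press, 1983.

\bibitem{KRB} D. J. Kaup, A. Reiman and A. Bers, \emph{Space-time evolution of nonlinear three-wave interactions. I}, Rev. Modern Phys. 51 (1979).

\bibitem{ND} M. Nivala and B. Deconinck, \emph{Periodic finite-genus solutions of the KdV equation are orbitally stable}, Phys. D 239 (2010).

\bibitem{R} L. M. Rodrigues, \emph{Linear asymptotic stability and modulation behavior near periodic waves of the Korteweg--de Vries equation}, J. Funct. Anal. 274 (2018).

\bibitem{SU} G. Schneider and H. Uecker, \emph{Nonlinear PDEs: A Dynamical Systems Approach}, Grad. Stud. Math. 182, Amer. Math. Soc., 2017.

\end{thebibliography}
\end{document}
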